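\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,twoside,centering]{geometry}

\title[Algebras of dimension less than $d$]
{Stably $d$-Calabi-Yau algebras and $\tau_d$-finite algebras
have dimension less than $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\hh}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\Dsg}{\mathcal{D}_{\mathrm{sg}}}
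\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1 \rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{constr}[theorem]{Construction}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that if the singularity category of a finite-dimensional Gorenstein
algebra is $d$-Calabi-Yau for some $d \geq 1$, then its Rouquier dimension is
less than $d$, and that the same bound holds for the derived category of a
$\tau_d$-finite algebra. It follows that the singularity category of any
idempotent subalgebra of a $2$-Calabi-Yau-tilted algebra has dimension at most
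$2$, which is best possible, and that Orlov's conjecture on the dimension of
derived categories holds for all smooth rational surfaces.
\end{abstract}

\maketitle

\section{Introduction}

An algebra is \emph{$m$-Calabi-Yau-tilted} if it is the endomorphism algebra of
an $m$-cluster-tilting object $T$ in a triangulated $m$-Calabi-Yau category
$\cC$. For $m=2$ these algebras come from the categorification of cluster
algebras, and by the work of Amiot~\cite{Amiot09} they include all
finite-dimensional Jacobian algebras of quivers with potential. Keller and
Reiten~\cite{KellerReiten07} proved that they are Gorenstein and that their
singularity categories are $3$-Calabi-Yau. For $m>2$ the analogous statement
holds when $T$ satisfies
\begin{equation} \label{e:vosnex}
\tag{$\star$}
\Hom_{\cC}(T, \Sigma^{-i} T)=0 \quad \text{for $0 < i < m-1$},
\end{equation}
see~\cite{Beligiannis15,KellerReiten08}. Without this condition there is no
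restriction at all: Ladkani~\cite{Ladkani16} showed that over an algebraically
closed field every finite-dimensional algebra is $m$-Calabi-Yau-tilted for each
$m>2$.

This raises the question of how special the case $m=2$ is. Neither the
Gorenstein nor the Calabi-Yau property passes from an algebra $A$ to its
idempotent subalgebras $eAe$, so one might expect every algebra to occur as an
idempotent subalgebra of a $2$-Calabi-Yau-tilted algebra. We show that this is
false, because the Calabi-Yau property bounds the size of the whole module
category.

Size is measured here by the \emph{dimension} of a triangulated category in the
sense of Rouquier~\cite{Rouquier08}, that is, the number of cones needed to
build all objects from a single one. The standard upper bounds for it are given
by the Loewy length and the global dimension, and both of these are unbounded
on $2$-Calabi-Yau-tilted algebras. Our main results are two bounds of a
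different kind. Let $A$ be a finite-dimensional algebra over a field and let
$d \geq 1$.
\begin{itemize}
\item
If $A$ is Gorenstein and its singularity category $\Dsg(A)$ is $d$-Calabi-Yau,
possibly up to an automorphism of $A$, then $\dim \Dsg(A) \leq d-1$
(Theorem~\ref{t:stable}).

\item
If $\gldim A \leq d$ and $A$ is $\tau_d$-finite, then
$\dim \Db(\md A) \leq d-1$ (Theorem~\ref{t:derived}).
\end{itemize}
The second hypothesis is the one under which Amiot~\cite{Amiot09} and
Guo~\cite{Guo11} attach a $\Hom$-finite $d$-cluster category to $A$. Both
bounds are attained for every $d$.

The first theorem implies that $\dim \Dsg(eAe) \leq 2$ for every
$2$-Calabi-Yau-tilted algebra $A$ and every idempotent $e$. For instance, the
exterior algebra on four generators is not the endomorphism algebra of a rigid
object in any $2$-Calabi-Yau category having a cluster-tilting object. It also
implies that the stable category of a periodic algebra of period $p \geq 2$ has
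dimension at most $p-2$.

The second theorem has a consequence in algebraic geometry.
Orlov~\cite{Orlov09} conjectured that $\dim \Db(\coh X) = \dim X$ for every
smooth quasi-projective variety $X$, and proved this for curves. Among
surfaces, the conjecture was established for del Pezzo surfaces by Ballard and
Favero~\cite{BallardFavero12}, for blow-ups of the plane in at most nine
distinct points by Pirozhkov~\cite{Pirozhkov23}, and for certain log Calabi-Yau
surfaces by Bai and C\^ot\'e~\cite{BaiCote23}. It also holds for toric
varieties~\cite{FaveroHuang23,HHL24}. We prove it for \emph{all} smooth
rational surfaces, and for all varieties obtained from $\bP^n$ by blowing up
any finite sequence of points (Corollary~\ref{c:rational}). To our knowledge
these cases were open.

Some instances of the two bounds are known from cluster-tilting theory. A
triangulated category with a $d$-cluster-tilting object has dimension at most
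$d-1$~\cite[Theorem~3.1]{IyamaYoshino08}, and this covers the stable categories
of preprojective algebras of Dynkin type~\cite{GLS06} and their higher
analogues~\cite{IyamaOppermann13}. In general no such object exists; the stable
category of the Jacobian algebra $\mathbb{C}[x]/(x^3)$ has no non-zero rigid
objects. Similarly, Iyama~\cite{Iyama11} found a $d$-cluster-tilting
subcategory in the derived category of a $\tau_d$-finite algebra. It gives the
second bound when it has finitely many indecomposables up to suspension, as
happens for fractionally Calabi-Yau algebras, but not for the algebras coming
from rational surfaces.

Our proofs use no rigid objects. By the ghost lemma, it is enough to show that
a product of $d$ extensions vanishes if each of them stays exact under finitely
many suitable functors. Serre duality turns this into the vanishing of a trace.
We then filter all the objects involved in such a way that the trace does not
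change on passing from one step of the filtration to the next, just as one
proves that a nilpotent linear map has trace zero. For the first theorem we use
the radical filtration, and the generator is built from the modules
$A/(\operatorname{rad} A)^j$ that underlie the bounds by the Loewy length due
to Auslander and Rouquier. For the second theorem we refine the canonical
truncations of a complex by means of the powers of the Serre functor.

\section{Recollections}

\subsection{Notations}

We work over a field $K$ and write $D=\Hom_K(-,K)$. Algebras are
finite-dimensional, and $\md A$ is the category of finite-dimensional right
$A$-modules. Categories and functors are $K$-linear, $\Sigma$ is the
suspension, and $\add G$ consists of the direct summands of finite direct sums
of copies of $G$.

\begin{defn}
Let $\cC$ be a $\Hom$-finite triangulated category, let $d \in \bZ$ and let
$\Theta \colon \cC \to \cC$ be a functor. A \emph{$(d,\Theta)$-duality} on
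$\cC$ is a family of non-degenerate bilinear forms
\[
(-,-) \colon \Hom_{\cC}(X,\Sigma^d Y) \times \Hom_{\cC}(\Theta Y, X) \to K
\]
which is natural in $X$ and $Y$, in the sense that
\begin{equation} \label{e:natural}
(\xi u, \psi) = (\xi, u \psi)
\qquad \text{and} \qquad
((\Sigma^d v) \xi, \psi) = (\xi, \psi (\Theta v))
\end{equation}
whenever the compositions are defined. The category $\cC$ is
\emph{$d$-Calabi-Yau} if it has a $(d,\id)$-duality.
\end{defn}

We do not require any compatibility of the forms with triangles or with a
dg-enhancement. Given morphisms $\xi_i \colon N_{i-1} \to \Sigma N_i$ for
$1 \leq i \leq d$, we denote their product by
\[
\xi_d \cdots \xi_1 = (\Sigma^{d-1} \xi_d) \circ \dots \circ (\Sigma \xi_2)
\circ \xi_1 \colon N_0 \to \Sigma^d N_d .
\]

\subsection{Dimensions of triangulated categories}

Let $G$ be an object of a triangulated category $\cC$. Denote by $\gen{G}_1$
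the class of direct summands of finite direct sums of objects $\Sigma^n G$ with
$n \in \bZ$. For $r \geq 2$, let $\gen{G}_r$ be the class of direct summands of
objects $X$ occurring in a triangle $X' \to X \to X'' \to \Sigma X'$ with
$X' \in \gen{G}_{r-1}$ and $X'' \in \gen{G}_1$.

\begin{defn}[\cite{Rouquier08,Oppermann09}]
The \emph{dimension} $\dim \cC$ is the least $r \geq 0$ such that
$\cC = \gen{G}_{r+1}$ for some object $G$. For an algebra $A$, we denote by
$\dim (\md A)$ the least $r \geq 0$ such that $\md A \subseteq \gen{G}_{r+1}$
for some $G \in \Db(\md A)$.
\end{defn}

A morphism $f$ is a \emph{$G$-ghost} if $\Hom_{\cC}(\Sigma^n G, f)=0$ for all
$n \in \bZ$, and a \emph{$G$-coghost} if $\Hom_{\cC}(f, \Sigma^n G)=0$ for all
$n \in \bZ$. We need two standard forms of the ghost lemma,
see~\cite{Christensen98,Rouquier08}.

\begin{lemma} \label{l:ghost}
Let $G \in \cC$ and let $r \geq 1$.
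\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item \label{it:ghost:upper}
Assume that $\bigoplus_n \Hom_{\cC}(\Sigma^n G, X)$ is finite-dimensional for
each $X \in \cC$ and that every composition of $r$ $G$-ghosts vanishes. Then
$\cC = \gen{G}_r$.

\item \label{it:ghost:lower}
A composition of $r$ $G$-coghosts ending at an object of $\gen{G}_r$ vanishes.
\end{enumerate}
\end{lemma}
\begin{proof}
For~\eqref{it:ghost:upper}, start with any object $X_0$ and let $X_{i+1}$ be
the cone of the evaluation map
$\bigoplus_n \Hom_{\cC}(\Sigma^n G, X_i) \otimes_K \Sigma^n G \to X_i$.
Each $X_i \to X_{i+1}$ is a $G$-ghost, so $X_0 \to X_r$ vanishes and
$\Sigma X_0$ is a direct summand of its cone. This cone lies in $\gen{G}_r$ by
the octahedral axiom. Part~\eqref{it:ghost:lower} follows by induction on $r$
from the triangles defining $\gen{G}_r$.
\end{proof}

The \emph{singularity category} of an algebra $A$ is the Verdier quotient
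$\Dsg(A) = \Db(\md A)/\per A$. When $A$ is self-injective it is the stable
module category.

\begin{lemma} \label{l:corner}
For any idempotent $e \in A$ one has
\[
\dim \Dsg(eAe) \leq \dim (\md eAe) \leq \dim (\md A).
\]
\end{lemma}
\begin{proof}
A triangle functor $F$ maps $\gen{G}_r$ into $\gen{FG}_r$. The first inequality
follows since every object of a singularity category is a suspension of a
module. The second follows since the functor $\md A \to \md eAe$,
$M \mapsto Me$, is exact and essentially surjective.
\end{proof}

\subsection{Gorenstein algebras and Calabi-Yau-tilted algebras}

An algebra $A$ is \emph{Gorenstein of dimension at most $g$} if
$\id_A A \leq g$ and $\pd_A DA \leq g$. A module $N$ over such an algebra is
\emph{Cohen-Macaulay} if $\Ext^i_A(N,A)=0$ for all $i>0$.

\begin{theorem}[\cite{AuslanderBuchweitz89,Buchweitz21}] \label{t:Buchweitz}
Let $A$ be Gorenstein of dimension at most $g$.
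\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item \label{it:B:obj}
The $i$-th syzygy of any module is Cohen-Macaulay for $i \geq g$. Every
Cohen-Macaulay module embeds in a projective module, and every object of
$\Dsg(A)$ is isomorphic to a Cohen-Macaulay module.

\item \label{it:B:hom}
If $N$ is Cohen-Macaulay and $M \in \md A$, then the canonical map
$\Ext^i_A(N,M) \to \Hom_{\Dsg(A)}(N,\Sigma^i M)$ is surjective for $i=0$ and
bijective for $i>0$.

\item \label{it:B:approx}
For each module $V$ there is a homomorphism $W \to V$ with $W$ Cohen-Macaulay
through which all homomorphisms from Cohen-Macaulay modules to $V$ factor.
\end{enumerate}
\end{theorem}

\begin{defn}
Let $m \geq 2$ and let $\cC$ be an $m$-Calabi-Yau category with split
idempotents. An object $T$ is \emph{$m$-cluster-tilting} if $\add T$ consists
exactly of the objects $X$ with $\Hom_{\cC}(X,\Sigma^i T)=0$ for $0<i<m$. The
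algebra $\End_{\cC}(T)$ is then called \emph{$m$-Calabi-Yau-tilted}.
\end{defn}

\begin{theorem}[\protect{\cite[\S\S2--3]{KellerReiten07},
\cite[\S4]{KellerReiten08}, \cite[Theorem~B]{Beligiannis15}}] \label{t:KR}
Let $K$ be algebraically closed and let $T$ be an $m$-cluster-tilting object
satisfying~\eqref{e:vosnex}, a condition which is empty for $m=2$. Then
$A=\End_{\cC}(T)$ is Gorenstein of dimension at most $m-1$ and $\Dsg(A)$ is
$(m+1)$-Calabi-Yau.
\end{theorem}

\subsection{$\tau_d$-finite algebras}
\label{ssec:taud}

Let $\gldim A \leq d$. Denote by $\cD^{\leq n}$ and $\cD^{\geq n}$ the
subcategories of $\Db(\md A)$ formed by the complexes whose cohomology lies in
the indicated degrees. The category $\Db(\md A)$ has the Serre functor
$-\otimes^{\mathbf{L}}_A DA$, and therefore it has a $(d,\Theta)$-duality for
the autoequivalence
\begin{equation} \label{e:Theta}
\Theta = \Sigma^d \RHom_A(DA,-) .
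\end{equation}
Since $\pd_A DA \leq d$, we have
$\Theta(\cD^{\leq n}) \subseteq \cD^{\leq n}$ for all $n$.

\begin{defn}[\cite{Iyama11}]
An algebra $A$ is \emph{$\tau_d$-finite} if $\gldim A \leq d$ and
$\hh^0(\Theta^L A)=0$ for some $L \geq 1$.
\end{defn}

The module $\hh^0(\Theta^j A)$ is the $j$-th tensor power of the bimodule
$\Ext^d_A(DA,A)$. Thus the condition says that the $(d+1)$-Calabi-Yau
completion of $A$ has finite-dimensional zeroth cohomology.

\section{The bounds}

\subsection{Dualities and filtrations}

Both proofs rest on the following observation, which compares the values of a
duality on two consecutive steps of a filtration.

\begin{lemma} \label{l:step}
Let $\cC$ have a $(d,\Theta)$-duality. Consider morphisms $u \colon X' \to X$,
$v \colon Y' \to Y$ and
\[
\xi \colon X \to \Sigma^d Y, \quad \xi' \colon X' \to \Sigma^d Y', \quad
\psi \colon \Theta Y \to X, \quad \psi' \colon \Theta Y' \to X'
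\]
such that $\xi u = (\Sigma^d v) \xi'$ and $\psi (\Theta v) = u \psi'$. Then
$(\xi,\psi)=(\xi',\psi')$ in each of the following cases:
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item \label{it:step:eta}
there is $\eta \colon X \to \Sigma^d Y'$ with $\xi = (\Sigma^d v) \eta$ and
$\xi' = \eta u$;

\item \label{it:step:chi}
there is $\chi \colon \Theta Y \to X'$ with $\psi = u \chi$ and
$\psi' = \chi (\Theta v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{e:natural} we have in the first case
\[
(\xi,\psi) = (\eta, \psi(\Theta v)) = (\eta, u\psi') = (\xi',\psi'),
\]
and in the second case
\[
(\xi,\psi) = (\xi u, \chi) = ((\Sigma^d v)\xi', \chi) = (\xi',\psi') . \qedhere
\]
\end{proof}

\subsection{Stably $d$-Calabi-Yau algebras have dimension less than $d$}

In this section $A$ is a Gorenstein algebra with radical $\fr$, and $d \geq 1$.
An autoequivalence $\theta$ of $\md A$ preserves projective modules,
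Cohen-Macaulay modules and radical series. We also write $\theta$ for the
induced autoequivalence of $\Dsg(A)$.

\begin{defn}
We call $A$ \emph{twisted stably $d$-Calabi-Yau} if $\Dsg(A)$ has a
$(d,\theta)$-duality for some autoequivalence $\theta$ of $\md A$.
\end{defn}

\begin{defn}
An exact sequence $0 \to N \to E \to M \to 0$ in $\md A$ is \emph{$\fr$-exact}
if $0 \to N\fr^j \to E\fr^j \to M\fr^j \to 0$ is exact for all $j \geq 0$.
\end{defn}

For an $\fr$-exact sequence with class $\xi \colon M \to \Sigma N$ in
$\Dsg(A)$, let $\xi^{(j)} \colon M\fr^j \to \Sigma N\fr^j$ be the class of the
$j$-th of these sequences. The morphisms $\xi^{(j)}$ commute with the
inclusions.

\begin{lemma} \label{l:raise}
Consider an $\fr$-exact sequence as above, let $j \geq 0$ and denote by
$u \colon M\fr^{j+1} \to M\fr^j$ and $v \colon N\fr^{j+1} \to N\fr^j$ the
inclusions. There is $\eta \colon M\fr^j \to \Sigma N\fr^{j+1}$ such that
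$\xi^{(j)} = (\Sigma v)\eta$ and $\xi^{(j+1)} = \eta u$.
\end{lemma}
\begin{proof}
The sequence
\[
0 \to N\fr^j/N\fr^{j+1} \to E\fr^j/E\fr^{j+1} \to M\fr^j/M\fr^{j+1} \to 0
\]
is exact and its middle term is semisimple. Choose a complement of its left
term and let $E' \subseteq E\fr^j$ be the preimage of this complement. Then
$E'$ contains $E\fr^{j+1}$ and maps onto $M\fr^j$ with kernel $N\fr^{j+1}$. The
exact sequence $0 \to N\fr^{j+1} \to E' \to M\fr^j \to 0$ contains the sequence
defining $\xi^{(j+1)}$ and is contained in the one defining $\xi^{(j)}$, so its
class $\eta$ has the required properties.
\end{proof}

\begin{prop} \label{p:stable}
Let $A$ be twisted stably $d$-Calabi-Yau. For $1 \leq i \leq d$, let
$0 \to N_i \to E_i \to N_{i-1} \to 0$ be an $\fr$-exact sequence with class
$\xi_i$. If $N_d$ is Cohen-Macaulay, then $\xi_d \cdots \xi_1 = 0$ in
$\Dsg(A)$.
\end{prop}
\begin{proof}
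Put $\xi = \xi_d \cdots \xi_1$. It suffices to show that $(\xi,\psi)=0$ for
each $\psi \colon \theta N_d \to N_0$ in $\Dsg(A)$. By
Theorem~\ref{t:Buchweitz}\eqref{it:B:hom} we can represent $\psi$ by a
homomorphism of modules. It restricts to homomorphisms
$\psi^{(j)} \colon \theta(N_d \fr^j) \to N_0 \fr^j$. Set
\[
\xi^{(j)} = \xi_d^{(j)} \cdots \xi_1^{(j)} \colon
N_0\fr^j \to \Sigma^d N_d \fr^j .
\]
Both families of morphisms commute with the inclusions.

Fix $j$ and let $\eta_1 \colon N_0 \fr^j \to \Sigma N_1 \fr^{j+1}$ be given by
Lemma~\ref{l:raise} for the first sequence. The product
$\eta = \xi_d^{(j+1)} \cdots \xi_2^{(j+1)} \eta_1$ satisfies
condition~\eqref{it:step:eta} of Lemma~\ref{l:step} for the inclusions of
$N_0\fr^{j+1}$ in $N_0\fr^j$ and of $N_d\fr^{j+1}$ in $N_d\fr^j$. Therefore
$(\xi^{(j)},\psi^{(j)}) = (\xi^{(j+1)},\psi^{(j+1)})$. This common value is
$(\xi,\psi)$ for $j=0$, and it is zero as soon as $\fr^j=0$.
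\end{proof}

\begin{constr} \label{con:stable}
Choose $\ell$ with $\fr^\ell=0$ and let $V = \bigoplus_{j=1}^{\ell} D(A/\fr^j)$.
Choose $W \to V$ as in Theorem~\ref{t:Buchweitz}\eqref{it:B:approx} and set
$G = A \oplus W$. When $A$ is self-injective one can take $W=V$.
\end{constr}

\begin{lemma} \label{l:approx}
Any Cohen-Macaulay module $N$ occurs in an $\fr$-exact sequence
$0 \to N \to E \to M \to 0$ with $E \in \add G$ and $M$ Cohen-Macaulay.
\end{lemma}
\begin{proof}
Let $N \to E = G^s$ be the map whose components form a basis of $\Hom_A(N,G)$,
and let $M$ be its cokernel. Every homomorphism from $N$ to a module in
$\add G$ extends to $E$. As $N$ embeds in a projective module, $N \to E$ is
injective. Since $\Hom_A(E,A) \to \Hom_A(N,A)$ is surjective and both $N$ and
$E$ are Cohen-Macaulay, so is $M$.

Every homomorphism $N \to V$ factors through $W$ and hence extends to $E$. Thus
the sequence stays exact under each of the functors
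$\Hom_A(-,D(A/\fr^j)) \cong D(- \otimes_A A/\fr^j)$. This means that
$0 \to N/N\fr^j \to E/E\fr^j \to M/M\fr^j \to 0$ is exact for all $j$, and the
snake lemma shows that the sequence is $\fr$-exact.
\end{proof}

\begin{theorem} \label{t:stable}
Let $A$ be a Gorenstein algebra which is twisted stably $d$-Calabi-Yau for some
$d \geq 1$, and let $G$ be the module of Construction~\ref{con:stable}. Then:
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item \label{it:t:sg}
$\Dsg(A) = \gen{G}_d$, hence $\dim \Dsg(A) \leq d-1$.

\item \label{it:t:mod}
If $A$ is Gorenstein of dimension at most $d-1$, then
$\md A \subseteq \gen{G}_d$ in $\Db(\md A)$, hence $\dim (\md A) \leq d-1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $N$ be a Cohen-Macaulay module. Starting from $N_d=N$ and applying
Lemma~\ref{l:approx} $d$ times, we get $\fr$-exact sequences
$0 \to N_i \to E_i \to N_{i-1} \to 0$ of Cohen-Macaulay modules with
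$E_i \in \add G$. By Proposition~\ref{p:stable} and
Theorem~\ref{t:Buchweitz}\eqref{it:B:hom}, their Yoneda product vanishes in
$\Ext^d_A(N_0,N)$.

Let $E$ be the complex $E_d \to E_{d-1} \to \dots \to E_1$ placed in degrees
$0,\dots,d-1$. In $\Db(\md A)$ there is a triangle
\[
N \to E \to \Sigma^{1-d} N_0 \to \Sigma N
\]
whose last morphism is the Yoneda product, up to sign and suspension. Hence $N$
is a direct summand of $E$ in $\Db(\md A)$. A complex with terms in $\add G$
which is concentrated in $d$ consecutive degrees belongs to $\gen{G}_d$. In
view of Theorem~\ref{t:Buchweitz}\eqref{it:B:obj}, this
proves~\eqref{it:t:sg}. It also proves~\eqref{it:t:mod} when $d=1$, since all
modules are then Cohen-Macaulay.

For~\eqref{it:t:mod} with $d \geq 2$, let $M \in \md A$ and choose an exact
sequence
\[
0 \to N \to P_{d-2} \to \dots \to P_0 \to M \to 0
\]
with each $P_i$ projective. Then $N$ is Cohen-Macaulay, and $M$ is the cone of
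a morphism $\Sigma^{d-2} N \to P$, where $P$ is the complex
$P_{d-2} \to \dots \to P_0$ in degrees $2-d,\dots,0$. Composing with a
retraction $E \to N$, we get a morphism $\Sigma^{d-2} E \to P$ in $\Db(\md A)$
whose cone has $M$ as a direct summand. Since $\Ext^i_A(G,A)=0$ for $i>0$, this
morphism is represented by a chain map. The mapping cone has terms in $\add G$
and is concentrated in degrees $1-d,\dots,0$, so $M \in \gen{G}_d$.
\end{proof}

\begin{cor} \label{c:CYtilted}
Let $K$ be algebraically closed and let $A=\End_{\cC}(T)$ for an
$m$-cluster-tilting object $T$ in an $m$-Calabi-Yau category $\cC$, where
$m \geq 2$. If $m>2$, assume that $T$ satisfies~\eqref{e:vosnex}. Then
\[
\dim \Dsg(eAe) \leq \dim (\md eAe) \leq m
\]
for every idempotent $e \in A$.
\end{cor}
\begin{proof}
By Theorem~\ref{t:KR} we can apply Theorem~\ref{t:stable}\eqref{it:t:mod} with
$d=m+1$. Now use Lemma~\ref{l:corner}.
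\end{proof}

\begin{remark} \label{rem:rigid}
The category $\cC$ need not be algebraic. If $m=2$, then every object $U$ of
$\cC$ which is \emph{rigid}, i.e.\ satisfies $\Hom_{\cC}(U,\Sigma U)=0$, is a
direct summand of a $2$-cluster-tilting object~\cite{AIR14,ZhouZhu11}. Hence
$\dim (\md \End_{\cC}(U)) \leq 2$ for all such $U$.
\end{remark}

A self-injective algebra $A$ is \emph{twisted $p$-periodic} if its $p$-th
syzygy as a bimodule is stably isomorphic to the bimodule $A_\sigma$ for some
automorphism $\sigma$ of $A$.

\begin{cor} \label{c:periodic}
If $A$ is twisted $p$-periodic for some $p \geq 2$, then its stable module
category has dimension at most $p-2$.
\end{cor}
\begin{proof}
On the stable category, $\Sigma^p$ is isomorphic to the functor induced by an
autoequivalence $\theta'$ of $\md A$. By the Auslander-Reiten formula the Serre
functor is $\Sigma^{-1}\nu$, where $\nu = -\otimes_A DA$ is also an
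autoequivalence of $\md A$. Hence there are natural isomorphisms
\[
\Hom(X,\Sigma^{p-1}Y) \cong D\Hom(\nu^{-1}\Sigma^p Y, X)
\cong D\Hom(\nu^{-1}\theta' Y, X)
\]
in $\Dsg(A)$, and Theorem~\ref{t:stable} applies with $d=p-1$.
\end{proof}

\subsection{$\tau_d$-finite algebras have dimension less than $d$}

In this section $A$ is a $\tau_d$-finite algebra with $d \geq 1$, the functor
$\Theta$ is given by~\eqref{e:Theta}, and $L \geq 1$ satisfies
$\hh^0(\Theta^L A)=0$. Complexes are bounded complexes in $\md A$, and $\Hom$
refers to $\Db(\md A)$. Note that $\Theta^j A \in \cD^{\leq 0}$ for all
$j \geq 0$.

\begin{lemma} \label{l:onto}
Let $g$ be a morphism between objects of $\cD^{\leq n}$. If $\hh^n(g)$ is
surjective, then so is $\hh^n(\Theta g)$.
\end{lemma}
\begin{proof}
The map $\hh^n(g)$ is surjective if and only if the cone of $g$ lies in
$\cD^{\leq n-1}$, and $\Theta$ preserves this subcategory.
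\end{proof}

\begin{defn}
For a complex $N$ and integers $n$ and $j \geq 0$, let $\hh^n_j(N)$ be the
submodule of $\hh^n(N)$ given by the sum of the images of the maps $\hh^n(g)$,
where $g$ runs over the morphisms $\Sigma^{-n}\Theta^j A \to N$ in
$\Db(\md A)$.
\end{defn}

\begin{lemma}
$\hh^n(N) = \hh^n_0(N) \supseteq \hh^n_1(N) \supseteq \dots \supseteq
\hh^n_L(N) = 0$.
\end{lemma}
\begin{proof}
The two equalities are clear. Choose a morphism $A^s \to \Theta A$ which is
surjective on $\hh^0$. By Lemma~\ref{l:onto}, the induced morphism
$(\Theta^j A)^s \to \Theta^{j+1} A$ is surjective on $\hh^0$ for each $j$, and
this gives the inclusions.
\end{proof}

\begin{constr} \label{con:filt}
Let $N$ be a complex. For $n \in \bZ$ and $0 \leq j < L$, let $Z^n_j$ be the
module of cocycles in $N^n$ whose class lies in $\hh^n_j(N)$, and define the
subcomplex
\[
F^n_j N = (\dots \to N^{n-2} \to N^{n-1} \to Z^n_j \to 0 \to \cdots) .
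\]
Set also $F^n_L N = F^{n-1}_0 N$. We get a chain of subcomplexes
\[
\dots \supseteq F^n_0 N \supseteq F^n_1 N \supseteq \dots \supseteq
F^n_L N = F^{n-1}_0 N \supseteq F^{n-1}_1 N \supseteq \cdots
\]
which is preserved by chain maps and refines the chain of canonical truncations
$F^n_0 N$. Its terms equal $N$ for $n \gg 0$ and vanish for $n \ll 0$.
\end{constr}

\begin{lemma} \label{l:lift}
Let $0 \leq j \leq L$ and let $Z \in \cD^{\leq n}$. A morphism
$g \colon Z \to N$ in $\Db(\md A)$ factors through the inclusion
$F^n_j N \to N$ if and only if the image of $\hh^n(g)$ lies in $\hh^n_j(N)$.
The factorization is then unique.
\end{lemma}
\begin{proof}
The quotient $Q = N/F^n_j N$ lies in $\cD^{\geq n}$ and
$\hh^n(Q) = \hh^n(N)/\hh^n_j(N)$. Hence $\Hom(Z,\Sigma^{-1}Q)=0$ and
$\Hom(Z,Q) \cong \Hom_A(\hh^n(Z),\hh^n(Q))$. Now apply $\Hom(Z,-)$ to the
triangle $F^n_j N \to N \to Q \to \Sigma F^n_j N$.
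\end{proof}

We next choose a generator whose ghosts are compatible with these filtrations.
The choice imitates the classical fact that subgroups of finite definition are
exact on pure exact sequences.

\begin{constr} \label{con:derived}
For $0 \leq j < L$, choose a $K$-basis $x_1,\dots,x_{s_j}$ of the space
$\hh^0(\Theta^j A) = \Hom(A,\Theta^j A)$. Complete the morphism $c_j$ with these
components to a triangle
\begin{equation} \label{e:Cj}
A \xrightarrow{c_j} (\Theta^j A)^{s_j} \to C_j \to \Sigma A
\end{equation}
and set $G = \bigoplus_{j=0}^{L-1} (\Theta^j A \oplus C_j)$.
\end{constr}

\begin{lemma} \label{l:exact}
Let $0 \to N \to E \to M \to 0$ be an exact sequence of complexes whose
connecting morphism $M \to \Sigma N$ is a $G$-ghost. Then
\[
0 \to F^n_j N \to F^n_j E \to F^n_j M \to 0
\]
is exact for all $n$ and $j$.
\end{lemma}
\begin{proof}
We may assume that $j<L$. For any complex $X$, the image of the map
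\[
\Hom((\Theta^j A)^{s_j}, \Sigma^n X) \to \Hom(A,\Sigma^n X) = \hh^n(X)
\]
induced by $c_j$ consists of the sums $\sum_i g_i x_i$ with
$g_i \colon \Theta^j A \to \Sigma^n X$. Since the $x_i$ form a basis, this
image is $\hh^n_j(X)$.

Applying $\Hom(-,X)$ to the triangle~\eqref{e:Cj} and its suspensions gives a
long exact sequence, which we view as an acyclic complex of vector spaces. By
the ghost assumption, the three acyclic complexes obtained for $X=N,E,M$ form a
short exact sequence. Their spaces of boundaries then form short exact
sequences as well, because taking cycles is left exact, taking boundaries
preserves surjections, and here cycles and boundaries coincide. Thus
\[
0 \to \hh^n_j(N) \to \hh^n_j(E) \to \hh^n_j(M) \to 0
\]
is exact.

Since $A \in \add G$, the connecting morphism vanishes on cohomology, so the
cocycles of $N$, $E$, $M$ form a short exact sequence in each degree. The same
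follows for the coboundaries. As $Z^n_j$ is an extension of $\hh^n_j$ by the
coboundaries of degree $n$, the modules $Z^n_j$ also form a short exact
sequence.
\end{proof}

\begin{prop} \label{p:derived}
Any composition of $d$ $G$-ghosts in $\Db(\md A)$ vanishes.
\end{prop}
\begin{proof}
Write the composition as $\xi = \xi_d \cdots \xi_1$, where the
$\xi_i \colon N_{i-1} \to \Sigma N_i$ are $G$-ghosts and the $N_i$ are bounded
complexes of projective modules. Each $\xi_i$ is represented by a chain map,
hence it is the connecting morphism of an exact sequence of complexes
$0 \to N_i \to E_i \to N_{i-1} \to 0$. By Lemma~\ref{l:exact} these sequences
stay exact under $F^n_j$. Multiplying their connecting morphisms, we get
morphisms
\[
\xi^n_j \colon F^n_j N_0 \to \Sigma^d F^n_j N_d
\]
which commute with the inclusions.

Let $\psi \colon \Theta N_d \to N_0$ be any morphism. We have to show that
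$(\xi,\psi)=0$. We claim that for $0 \leq j < L$ the composition
\begin{equation} \label{e:restrict}
\Theta F^n_j N_d \to \Theta N_d \xrightarrow{\psi} N_0
\end{equation}
factors through a morphism
$\chi^n_j \colon \Theta F^n_j N_d \to F^n_{j+1} N_0$.

Indeed, choose $g \colon (\Sigma^{-n}\Theta^j A)^s \to N_d$ such that the image
of $\hh^n(g)$ equals $\hh^n_j(N_d)$. By Lemma~\ref{l:lift}, $g$ lifts to a
morphism $g'$ with target $F^n_j N_d$, and $\hh^n(g')$ is surjective. By
Lemma~\ref{l:onto}, $\hh^n(\Theta g')$ is surjective too. Hence on $\hh^n$ the
composition~\eqref{e:restrict} has the same image as
\[
\psi (\Theta g) \colon (\Sigma^{-n}\Theta^{j+1} A)^s \to N_0 ,
\]
and this image lies in $\hh^n_{j+1}(N_0)$ by definition. Since
$\Theta F^n_j N_d \in \cD^{\leq n}$, the claim follows from Lemma~\ref{l:lift}.

In particular, \eqref{e:restrict} has a unique lift
$\psi^n_j \colon \Theta F^n_j N_d \to F^n_j N_0$. This holds also for $j=L$,
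with $\psi^n_L = \psi^{n-1}_0$. For $j<L$, denote by
$u \colon F^n_{j+1} N_0 \to F^n_j N_0$ and
$v \colon F^n_{j+1} N_d \to F^n_j N_d$ the inclusions. The uniqueness of the
lifts gives
\[
\psi^n_j = u \chi^n_j \qquad \text{and} \qquad
\psi^n_{j+1} = \chi^n_j (\Theta v) .
\]
We are therefore in case~\eqref{it:step:chi} of Lemma~\ref{l:step}, and
$(\xi^n_j,\psi^n_j) = (\xi^n_{j+1},\psi^n_{j+1})$. Thus this value is constant
along the whole chain of Construction~\ref{con:filt}. It equals $(\xi,\psi)$
for $n \gg 0$ and vanishes for $n \ll 0$.
\end{proof}

\begin{theorem} \label{t:derived}
Let $A$ be a $\tau_d$-finite algebra, where $d \geq 1$, and let $G$ be the
object of Construction~\ref{con:derived}. Then $\Db(\md A) = \gen{G}_d$, hence
$\dim \Db(\md A) \leq d-1$.
\end{theorem}
\begin{proof}
As $A$ has finite global dimension, the finiteness assumption of
Lemma~\ref{l:ghost}\eqref{it:ghost:upper} is satisfied. The result now follows
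from Proposition~\ref{p:derived}.
\end{proof}

\subsection{Rational surfaces have dimension two}

In this section $K$ is algebraically closed and $X$ is a smooth connected
projective variety of dimension $n$ with canonical bundle $\omega_X$. A vector
bundle $T$ on $X$ is \emph{tilting} if $\Ext^i_X(T,T)=0$ for $i>0$ and $T$
generates $\Db(\coh X)$ as a thick subcategory. In this case $A = \End_X(T)$
has finite global dimension and $\RHom_X(T,-)$ is an equivalence
$\Db(\coh X) \simeq \Db(\md A)$ taking $T$ to $A$.

\begin{defn}
We call a tilting bundle $T$ \emph{good} if
$\Ext^i_X(T, T \otimes \omega_X^{-1})=0$ for all $i \geq 2$.
\end{defn}

Ballard and Favero~\cite{BallardFavero12} proved the next statement under the
additional assumption that this group vanishes for $i=1$. That assumption fails
after sufficiently many blow-ups (Example~\ref{ex:eleven}), whereas goodness
is preserved (Lemma~\ref{l:blowup}).

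\begin{theorem} \label{t:good}
If $X$ has a good tilting bundle, then $\dim \Db(\coh X) = n$.
\end{theorem}
\begin{proof}
Let $T$ be good and let $A=\End_X(T)$. An equivalence commutes with Serre
functors, so $\RHom_A(DA,-)$ corresponds to
$\Sigma^{-n}(- \otimes \omega_X^{-1})$ and
\begin{equation} \label{e:gldim}
\Ext^{n+i}_A(DA,A) \cong \Ext^i_X(T, T \otimes \omega_X^{-1}) .
\end{equation}
Since $\gldim A$ is finite, it equals $\pd_A DA$, which is the largest $i$ with
$\Ext^i_A(DA,A) \neq 0$. Hence $\gldim A \leq n+1$.

For $d=n+1$ the functor $\Theta$ corresponds to
$\Sigma(- \otimes \omega_X^{-1})$, so
\[
\hh^0(\Theta^L A) \cong
\hh^L(X, T^\vee \otimes T \otimes \omega_X^{-L}) = 0
\quad \text{for $L>n$.}
\]
Thus $A$ is $\tau_{n+1}$-finite, and $\dim \Db(\coh X) \leq n$ by
Theorem~\ref{t:derived}. The opposite inequality holds for every
variety~\cite[Theorem~7.17]{Rouquier08}.
\end{proof}

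The proof of the next lemma uses universal extensions, following the
construction of tilting bundles on rational surfaces by Hille and
Perling~\cite{HillePerling14}.

\begin{lemma} \label{l:blowup}
Let $n \geq 2$ and let $\pi \colon Y \to X$ be the blow-up of a point. If $X$
has a good tilting bundle, then so does $Y$.
\end{lemma}
\begin{proof}
Let $T$ be a good tilting bundle on $X$, let $\cI$ be the ideal sheaf of the
point and let $E \cong \bP^{n-1}$ be the exceptional divisor. Put
$T_a = \pi^*T \otimes \cO_Y(aE)$ for $0 \leq a \leq n-1$. The quotient
$T_a/T_{a-1}$ is a non-zero direct sum of copies of $\cO_E(-a)$, so the bundles
$T_a$ generate $\Db(\coh Y)$ by the blow-up formula~\cite{Orlov92}.

Recall that $\mathbf{R}\pi_* \cO_Y(-cE)$ equals $\cI^c$ for $c \geq 0$ and
equals $\cO_X$ for $1-n \leq c \leq 0$, and that
$\omega_Y \cong \pi^*\omega_X \otimes \cO_Y((n-1)E)$. Since $\cO_X/\cI^c$ has
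finite length, $\hh^i(X, \cE \otimes \cI^c) \cong \hh^i(X,\cE)$ for any vector
bundle $\cE$ and any $i \geq 2$. The projection formula now gives
\begin{align}
\Ext^1_Y(T_a,T_b) &= 0 && \text{for $a \leq b$,} \label{e:ext1} \\
\Ext^i_Y(T_a,T_b) &= 0 = \Ext^i_Y(T_a, T_b \otimes \omega_Y^{-1})
&& \text{for all $a,b$ and $i \geq 2$.} \label{e:ext2}
\end{align}
In the last group the relevant value of $c$ is $a-b+n-1 \geq 0$.

Fix $a$. We construct vector bundles $Q_a, Q_{a-1}, \dots, Q_0$ such that
$\Ext^1_Y(Q_b,T_{b'})=0$ for all $b' \geq b$. Take $Q_a=T_a$. Given $Q_{b+1}$,
let
\[
0 \to T_b^{\,s} \to Q_b \to Q_{b+1} \to 0
\]
be the extension whose components form a basis of $\Ext^1_Y(Q_{b+1},T_b)$. The
required vanishing follows from the long exact sequence and~\eqref{e:ext1},
using for $b'=b$ that $\Hom_Y(T_b^{\,s},T_b) \to \Ext^1_Y(Q_{b+1},T_b)$ is
surjective.

Denote the resulting bundle $Q_0$ by $P_a$ and let $P=\bigoplus_a P_a$. Each
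$P_a$ maps onto $T_a$ with a kernel filtered by bundles $T_b$ with $b<a$. Hence
$P$ generates $\Db(\coh Y)$. Since $\Ext^1_Y(P,T_b)=0$ for all $b$, we have
$\Ext^1_Y(P,P)=0$. Finally, \eqref{e:ext2} shows that $\Ext^i_Y(P,P)$ and
$\Ext^i_Y(P,P \otimes \omega_Y^{-1})$ vanish for $i \geq 2$.
\end{proof}

\begin{lemma} \label{l:minimal}
Projective spaces and Hirzebruch surfaces have good tilting bundles.
\end{lemma}
\begin{proof}
On $\bP^n$ take Beilinson's bundle $T=\bigoplus_{a=0}^n \cO(a)$. Then
$T^\vee \otimes T \otimes \omega^{-1}$ is a sum of line bundles of positive
degree, so it has no higher cohomology.

Let $q \colon X \to \bP^1$ be a Hirzebruch surface, and let $\cO_X(1)$ be the
line bundle of degree $1$ on the fibres with
$q_*\cO_X(1) = \cO \oplus \cO(e)$, where $e \geq 0$. The bundle
\[
T = \bigoplus_{a,b \in \{0,1\}} \cO_X(a) \otimes q^*\cO(b)
\]
generates $\Db(\coh X)$ by~\cite{Orlov92}. It is tilting because
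$\mathbf{R}q_*(T^\vee \otimes T)$ is a sum of line bundles of degree at least
$-1$ on $\bP^1$. The summands of $T^\vee \otimes T \otimes \omega_X^{-1}$ have
positive degree on the fibres of $q$. Their cohomology is therefore that of
vector bundles on $\bP^1$, and it vanishes in degrees at least~$2$.
\end{proof}

\begin{cor} \label{c:rational}
Orlov's conjecture $\dim \Db(\coh U) = \dim U$ holds in the following cases:
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item \label{it:c:surf}
$U$ is a smooth quasi-projective rational surface;

\item \label{it:c:Pn}
$U$ is a non-empty open subset of a variety obtained from $\bP^n$ by a finite
sequence of blow-ups of points, infinitely near points being allowed.
\end{enumerate}
\end{cor}
\begin{proof}
In case~\eqref{it:c:surf}, $U$ is open in a smooth projective rational surface,
and such a surface is obtained from $\bP^2$ or from a Hirzebruch surface by
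blowing up points. So in both cases Lemmas~\ref{l:blowup} and~\ref{l:minimal}
show that $U$ is open in a variety $X$ with a good tilting bundle. The
restriction functor $\Db(\coh X) \to \Db(\coh U)$ is essentially surjective,
hence $\dim \Db(\coh U) \leq \dim U$ by Theorem~\ref{t:good}. The lower bound
is again~\cite[Theorem~7.17]{Rouquier08}.
\end{proof}

\subsection{Examples}

In this section $K=\mathbb{C}$.

\begin{example}
Let $B$ be the exterior algebra on $r$ generators. Its stable category has
dimension $r-1$ by a theorem of Rouquier~\cite{Rouquier06}.
By~\cite{Ladkani16} it is $m$-Calabi-Yau-tilted for every $m>2$, so the
condition~\eqref{e:vosnex} cannot be dropped from Corollary~\ref{c:CYtilted}.

On the other hand, if $r \geq m+2$ then the corollary shows that $B$ is not an
idempotent subalgebra of $\End_{\cC}(T)$ for any $m$-cluster-tilting object $T$
satisfying~\eqref{e:vosnex}. By Remark~\ref{rem:rigid}, for $r \geq 4$ it is
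not the endomorphism algebra of a rigid object in a $2$-Calabi-Yau category
having a $2$-cluster-tilting object.
\end{example}

\begin{example} \label{ex:eleven}
Let $X$ be the blow-up of $\bP^2$ in $r \geq 11$ points. By the Riemann-Roch
theorem $\chi(\omega_X^{-1}) = 10-r < 0$, so $\hh^1(X,\omega_X^{-1}) \neq 0$.
For any tilting bundle $T$ the sheaf $\cO_X$ is a direct summand of
$T^\vee \otimes T$, hence $\gldim \End_X(T) \geq 3$ by~\eqref{e:gldim}; compare
\cite{BallardFavero12}. Thus the equality $\dim \Db(\coh X)=2$ cannot be
obtained from the bound by the global dimension of a tilting bundle.

More generally, the endomorphism algebra of a good tilting bundle on a variety
of dimension $d-1$ attains the bound of Theorem~\ref{t:derived}.
\end{example}

Finally we show that the bounds of Theorem~\ref{t:stable} and
Corollary~\ref{c:periodic} are attained for all values of $d$ and $p$, and that
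of Corollary~\ref{c:CYtilted} for $m=2$. The argument by a general point is due
to Rouquier~\cite{Rouquier08} and Oppermann~\cite{Oppermann09}.

\begin{prop} \label{p:sharp}
For each $d \geq 2$ there is a self-injective algebra $\Pi$ whose stable
category is $d$-Calabi-Yau and has dimension $d-1$. It is twisted
$(d+1)$-periodic, and for $d=3$ it is $2$-Calabi-Yau-tilted.
\end{prop}
\begin{proof}
Let $\Pi$ be the $d$-preprojective algebra of a sufficiently large
$(d-1)$-representation-finite algebra of type $A$, and let $\Gamma$ be the
stable $(d-1)$-Auslander algebra of the latter.
By~\cite[Theorem~1.1]{IyamaOppermann13}, $\Pi$ is self-injective and
$\Dsg(\Pi)$ is the generalized $d$-cluster category of $\Gamma$. In particular
it is $d$-Calabi-Yau and there is a faithful triangle functor
$\Db(\md \Gamma) \to \Dsg(\Pi)$. The twisted periodicity is proved
in~\cite{Dugas12}, and for $d=3$ the algebra $\Pi$ is $2$-Calabi-Yau-tilted
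by~\cite{Amiot09}. In view of Theorem~\ref{t:stable}, it remains to show that
$\dim \Dsg(\Pi) \geq d-1$.

The vertices of $\Gamma$ are the sequences $x_1<\dots<x_d$ in a long interval
of integers. The space of morphisms from $x$ to $y$ is $K$ if
\[
x_1 \leq y_1 < x_2 \leq y_2 < \dots < x_d \leq y_d
\]
and zero otherwise, and composition is given by multiplication in
$K$~\cite[\S3]{OppermannThomas12}. Let the $x_i$ range over $d$ successive
disjoint intervals with $2d-1$ elements each. This yields an idempotent
subalgebra $B$ of $\Gamma$ isomorphic to the $d$-th tensor power of the path
algebra of the linearly oriented quiver $A_{2d-1}$, and hence a fully faithful
functor $\Db(\md B) \to \Db(\md \Gamma)$.

Let $\bX$ be the Geigle-Lenzing projective space obtained by attaching the
weights $2,2d,\dots,2d$ to $d+1$ hyperplanes in general position in
$\bP^{d-1}$. The reciprocals of these weights add up to $1$. By~\cite{HIMO23},
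$\Db(\coh \bX)$ is then equivalent to the graded singularity category of its
coordinate ring, which is equivalent to $\Db(\md B)$. Identifying these
categories, we get a faithful triangle functor
$\iota \colon \Db(\coh \bX) \to \Dsg(\Pi)$.

Let $G \in \Dsg(\Pi)$. The cohomological functor $\Hom(\iota(-),G)$ on
$\per B = \Db(\md B)$ has finite-dimensional values, so
by~\cite[Lemma~2.14]{CKN01} it is represented by an object $G'$ of the
unbounded derived category of $B$. The cohomology of $G'$ is finite-dimensional
in each degree. We may therefore assume that $G'$ has countable dimension, and
write it as the union of an increasing sequence of finite-dimensional
subcomplexes $G_s$. Every morphism from a perfect complex to $G'$ factors
through some $G_s$.

View the $G_s$ as objects of $\Db(\coh \bX)$. Away from the hyperplanes, $\bX$
is an ordinary smooth variety of dimension $d-1$. Since $K$ is uncountable, it
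has a closed point $z$ there at which all the cohomology sheaves of all the
$G_s$ are locally free. Near $z$, each $G_s$ is then a direct sum of
suspensions of the structure sheaf $\cO$. Let $S$ be the simple sheaf at $z$.
As $\Ext^i(S,\cO)$ is non-zero only for $i=d-1$, every morphism
$S \to \Sigma S$ is a $G_s$-coghost for all $s$, so $\iota$ takes it to a
$G$-coghost.

The algebra $\Ext^*(S,S)$ is an exterior algebra on $d-1$ generators of degree
one. Applying $\iota$ to their product, we obtain a non-zero composition of
$d-1$ $G$-coghosts. By Lemma~\ref{l:ghost}\eqref{it:ghost:lower} we conclude
that $\Dsg(\Pi) \neq \gen{G}_{d-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIR14}
T.~Adachi, O.~Iyama, and I.~Reiten, \emph{$\tau$-tilting theory},
Compos. Math. \textbf{150} (2014), 415--452.

\bibitem{Amiot09}
C.~Amiot, \emph{Cluster categories for algebras of global dimension 2 and
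quivers with potential}, Ann. Inst. Fourier (Grenoble) \textbf{59} (2009),
2525--2590.

\bibitem{AuslanderBuchweitz89}
M.~Auslander and R.-O. Buchweitz, \emph{The homological theory of maximal
Cohen-Macaulay approximations}, M\'em. Soc. Math. France \textbf{38} (1989),
5--37.

\bibitem{BaiCote23}
S.~Bai and L.~C\^ot\'e, \emph{On the Rouquier dimension of wrapped Fukaya
categories and a conjecture of Orlov}, Compos. Math. \textbf{159} (2023),
437--487.

\bibitem{BallardFavero12}
M.~Ballard and D.~Favero, \emph{Hochschild dimensions of tilting objects},
Int. Math. Res. Not. IMRN (2012), no.~11, 2607--2645.

\bibitem{Beligiannis15}
A.~Beligiannis, \emph{Relative homology, higher cluster-tilting theory and
categorified Auslander-Iyama correspondence}, J. Algebra \textbf{444} (2015),
367--503.

\bibitem{Buchweitz21}
R.-O. Buchweitz, \emph{Maximal Cohen-Macaulay modules and Tate cohomology},
Math. Surveys Monogr., vol. 262, Amer. Math. Soc., 2021.

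\bibitem{Christensen98}
J.~D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts
and skeleta}, Adv. Math. \textbf{136} (1998), 284--339.

\bibitem{CKN01}
J.~D. Christensen, B.~Keller, and A.~Neeman, \emph{Failure of Brown
representability in derived categories}, Topology \textbf{40} (2001),
1339--1361.

\bibitem{Dugas12}
A.~Dugas, \emph{Periodicity of $d$-cluster-tilted algebras}, J. Algebra
\textbf{368} (2012), 40--52.

\bibitem{FaveroHuang23}
D.~Favero and J.~Huang, \emph{Rouquier dimension is Krull dimension for normal
toric varieties}, Eur. J. Math. \textbf{9} (2023).

\bibitem{GLS06}
C.~Geiss, B.~Leclerc, and J.~Schr\"oer, \emph{Rigid modules over preprojective
algebras}, Invent. Math. \textbf{165} (2006), 589--632.

\bibitem{Guo11}
L.~Guo, \emph{Cluster tilting objects in generalized higher cluster
categories}, J. Pure Appl. Algebra \textbf{215} (2011), 2055--2071.

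\bibitem{HHL24}
A.~Hanlon, J.~Hicks, and O.~Lazarev, \emph{Resolutions of toric subvarieties by
line bundles and applications}, Forum Math. Pi \textbf{12} (2024).

\bibitem{HIMO23}
M.~Herschend, O.~Iyama, H.~Minamoto, and S.~Oppermann, \emph{Representation
theory of Geigle-Lenzing complete intersections}, Mem. Amer. Math. Soc.
\textbf{285} (2023), no.~1412.

\bibitem{HillePerling14}
L.~Hille and M.~Perling, \emph{Tilting bundles on rational surfaces and
quasi-hereditary algebras}, Ann. Inst. Fourier (Grenoble) \textbf{64} (2014),
625--644.

\bibitem{Iyama11}
O.~Iyama, \emph{Cluster tilting for higher Auslander algebras}, Adv. Math.
\textbf{226} (2011), 1--61.

\bibitem{IyamaOppermann13}
O.~Iyama and S.~Oppermann, \emph{Stable categories of higher preprojective
algebras}, Adv. Math. \textbf{244} (2013), 23--68.

\bibitem{IyamaYoshino08}
O.~Iyama and Y.~Yoshino, \emph{Mutation in triangulated categories and rigid
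Cohen-Macaulay modules}, Invent. Math. \textbf{172} (2008), 117--168.

\bibitem{KellerReiten07}
B.~Keller and I.~Reiten, \emph{Cluster-tilted algebras are Gorenstein and
stably Calabi-Yau}, Adv. Math. \textbf{211}(2007), 123--151.

\bibitem{KellerReiten08}
B.~Keller and I.~Reiten, \emph{Acyclic Calabi-Yau categories}, Compos. Math.
\textbf{144} (2008), 1332--1348.

\bibitem{Ladkani16}
S.~Ladkani, \emph{Finite-dimensional algebras are $(m>2)$-Calabi-Yau-tilted},
arXiv:1603.09709.

\bibitem{Oppermann09}
S.~Oppermann, \emph{Lower bounds for Auslander's representation dimension},
Duke Math. J. \textbf{148} (2009), 211--249.

\bibitem{OppermannThomas12}
S.~Oppermann and H.~Thomas, \emph{Higher-dimensional cluster combinatorics and
representation theory}, J. Eur. Math. Soc. \textbf{14} (2012), 1679--1737.

\bibitem{Orlov92}
D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived
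categories of coherent sheaves}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{56}
(1992), 852--862.

\bibitem{Orlov09}
D.~Orlov, \emph{Remarks on generators and dimensions of triangulated
categories}, Mosc. Math. J. \textbf{9} (2009), no.~1.

\bibitem{Pirozhkov23}
D.~Pirozhkov, \emph{Rouquier dimension of some blow-ups}, Eur. J. Math.
\textbf{9} (2023).

\bibitem{Rouquier06}
R.~Rouquier, \emph{Representation dimension of exterior algebras}, Invent.
Math. \textbf{165} (2006), 357--367.

\bibitem{Rouquier08}
R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory
\textbf{1} (2008), 193--256.

\bibitem{ZhouZhu11}
Y.~Zhou and B.~Zhu, \emph{Maximal rigid subcategories in 2-Calabi-Yau
triangulated categories}, J. Algebra \textbf{348} (2011), 49--60.

\end{thebibliography}

\end{document}
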